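# Changing Constraints: A Dichotomy for Online Multistage Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the constraints and costs of a problem change over time, an algorithm must keep its solution good without changing it too often. Gupta, Talwar and Wieder studied this tradeoff for matroids and matchings, and asked which other combinatorial problems have good multistage algorithms. We answer the competitive-analysis version of this question for constraint satisfaction problems over any finite domain, when equality and constants are available.

If the constraint language has a near-unanimity polymorphism, we give a randomized online algorithm with competitive ratio $\exp(O((\log n)^{3/4}(\log\log n)^{1/4}))=n^{o(1)}$. Here $n$ is the number of variables, and the time horizon is arbitrary. This covers multistage minimum cut, 2-SAT, bipartization, and multiway cut with a fixed number of terminals.

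For every other language, all online algorithms have ratio at least $\exp((\log n)^{1-\varepsilon})$. If hard constraints may use temporary variables, the upper bound is unchanged and the lower bound rises to $\Omega(\sqrt n)$. All the bounds are information-theoretic.

## 1 Introduction

Consider an operator who runs $n$ services in two data centers. Each day brings new traffic between the services, new hosting prices, and new rules about which services must run together. The best placement for one day is a minimum cut. Moving a service also costs money, however, so following the daily optimum may be much worse than staying put. She would like to do nearly as well as the best sequence of placements in hindsight.

Gupta, Talwar and Wieder [GTW14] studied such *multistage* problems when the solution is a matroid base or a perfect matching. They asked whether problems that are easy in one shot have good multistage algorithms, and named minimum cut as one of the next cases to study. We look for a criterion that settles a whole family of problems at once. Fix a finite set $\Gamma$ of relations on a finite domain. In *Multistage Constraint Satisfaction* (MCS), each step presents a new list of hard and soft constraints from $\Gamma$. We pay for the soft constraints we violate and for the variables we change. (Section 2 has the formal definitions.)

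The criterion turns out to be the existence of a *near-unanimity polymorphism*. This is a rule that combines $k+1$ solutions into a new solution, variable by variable, and follows any $k$ of them that agree. For cuts and 2-SAT, the majority of three is such a rule. Horn clauses and linear equations have none.

In Sections 3 and 4 we show that every language with such a rule has an $n^{o(1)}$-competitive algorithm. Examples include directed minimum cut, 2-SAT, bipartization, and multiway cut and unique games with a fixed number of labels, all with arbitrary holding costs. We know of no published bound better than linear in $n$, even for minimum cut.

In Section 5 we show that every other language is strictly harder, even if constraints are only added. Our algorithm is not claimed to run in polynomial time, and our lower bounds need no complexity assumption.

### 1.1 Techniques

By the minimax theorem, we may assume that the input is random with a known distribution. The algorithm then has a posterior for the current position of the offline optimum. Following the posterior is too expensive, since it can fluctuate a great deal while very little is learned. We avoid this in three steps.

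First, we construct a concave potential on posteriors. Moving one variable changes it by $O(\log n)$, and its expected decrease pays for all significant changes in the pairwise geometry of the variables.

Second, we show that one starting point is good for the possible futures on average. The offline cost of starting there is at most $n^{o(1)}$ times the cost of the optimum plus the decrease in potential. To find this point, we glue polynomially many futures into one fractional solution and round it. The glued solution need not come from any distribution on assignments, so we need a rounding theorem that uses only pairwise information. This is where near-unanimity enters.

Third, we cut time into about $\Lambda$ phases, each carrying a $1/\Lambda$ share of the cost and information, and recurse from the good starting point of each phase. The loss in the second step does not grow with $\Lambda$, so we can keep the recursion shallow.

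### 1.2 Related Work

MCS is a metrical task system [BLS92] with exponentially many states, so the general algorithm of [BCLL19] has ratio $O(n^2)$. For minimum cut, convex function chasing [AGGT20, Sel20] applied to the Lovász extension gives $O(n)$. Much better ratios are known for matroids [GTW14], fractional covering [BCN14], and packing–covering with slack [BBLS23]. These results do not handle constraints such as $x_u\le x_v$ or $x_u\ne x_v$ that change over time and must hold exactly. For fully dynamic 2-recoloring with capacities, Rajaraman and Wasim [RW24] give a deterministic $O(n\log n)$-competitive algorithm. Offline, multistage minimum cut is solvable in polynomial time [BEK19].

Near-unanimity is necessary for constant-factor approximation of several one-shot problems, unless P = NP [DKM18, DHL25]. Barto and Kozik [BK16] and Dalmau et al. [DKK+19] round relaxations by deleting constraints until a consistency condition holds. We follow that plan and use Kozik's consistency theorem [Koz21]. The algorithm of [DKK+19] turns error $\varepsilon$ into $\varepsilon^{\Omega(1)}$, whereas our recursion needs linear dependence on $\varepsilon$. Our potential is an entropic transport cost, related in spirit to the entropy analysis of the cut-matching game [KKOV07].

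Our lower bounds use a variant of the gadgets for non-modular varieties in [BCV13]. The $\Omega(\sqrt n)$ bound parallels that of Doron-Arad and Naor [DN26] for online set cover. Appendix A adapts the recursive polynomial encodings of [DFK+11] to the online setting.

## 2 Maintaining Assignments

Throughout, $A$ is a fixed domain of size $q$, and $\Gamma$ is a fixed finite set of relations on $A$ that includes equality and all singletons $\{a\}$. Hidden constants may depend on $\Gamma$. We write $\|x-y\|$ for Hamming distance. By adding unused variables, we may assume $n$ is large.

#### Formal Definition of Problems

A *constraint* is a tuple of variables, possibly with repetitions, together with a relation. A *request* is a finite list of constraints from $\Gamma$ on the variables $[n]$, each with a penalty in $(0,\infty]$. Those with infinite penalty are *hard*, and we assume they are jointly satisfiable. Let $c_t(x)$ be the total penalty of the constraints of request $t$ that $x$ violates.

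Starting from a given $x_0\in A^n$, an online algorithm sees request $t$ and then picks $x_t$. Its cost is
$$\sum_t\big(\|x_t-x_{t-1}\|+c_t(x_t)\big).$$
Let $\mathrm{OPT}(\sigma;x_0)$ be the least cost for the request sequence $\sigma$. The adversary is oblivious. In the variant with *temporary variables*, hard constraints may also mention any number of extra variables, which exist for one step and cost nothing to set.

An operation $f:A^{k+1}\to A$ *preserves* a relation if applying it coordinatewise to tuples of the relation always gives a tuple of the relation. It is a *polymorphism* of $\Gamma$ if it preserves every relation in $\Gamma$. It is *near-unanimity* (NU) if $k\ge2$ and it returns $a$ whenever at least $k$ arguments equal $a$.

**Theorem 2.1.**

(a) *If $\Gamma$ has an NU polymorphism, there is a randomized online algorithm whose expected cost on every $\sigma$ is at most*
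$$\exp\!\big(O((\log n)^{3/4}(\log\log n)^{1/4})\big)\cdot \mathrm{OPT}(\sigma;x_0),$$
*even with temporary variables.*

(b) *Otherwise, for every $\varepsilon>0$ and all large $n$, every randomized online algorithm has competitive ratio at least $\exp((\log n)^{1-\varepsilon})$. With temporary variables the ratio is $\Omega(\sqrt n)$.*

Part (a) extends to polynomially bounded integer switching costs: replace each variable by copies tied by hard equalities.

#### Near-Unanimity and Local Consistency

Until Section 5, fix an NU polymorphism $f$ of arity $k+1$. By adding ignored arguments, assume that all relations in $\Gamma$ have arity at most $k$. Call a relation *closed* if $f$ preserves it. For closed $R$, a subset $R'\subseteq R$ *absorbs* $R$ if $f(r_0,\dots,r_k)\in R'$ whenever all $r_i$ lie in $R$ and at most one lies outside $R'$. Singletons absorb $A$. Conjunctions and projections preserve both closedness and absorption.

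An *instance* has a nonempty domain $A_v$ for each variable, and a list of constraints. It is *arc consistent* if every relation projects, at each coordinate, onto the domain of the variable there.

A *step* goes from one coordinate of a constraint to another, and its relation is the projection to these two coordinates. A *walk* $\alpha$ is a sequence of steps, each starting at the variable where the last one ended. Its relation is the composition of theirs, and $B+\alpha$ denotes the image of a set $B$. An arc consistent instance is *pq-consistent* if, for all closed walks $\alpha,\beta$ at any variable $v$, there is $j\ge0$ such that the relation of $(\alpha\beta)^j\alpha$ is reflexive on $A_v$.

We use three known results.

- **(F1)** [BP75] If a tuple is not in a closed relation, then some projection of it to at most $k$ coordinates is not in the corresponding projection of the relation.
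- **(F2)** [BKW12] Let $U$ be a closed relation, and let $Z\subseteq U^h$ be closed and contain all constant tuples. If $Z'$ absorbs $Z$ and projects onto $U$ in each of the $h$ coordinates, then $Z'$ contains a constant tuple.
- **(F3)** [Koz21] A pq-consistent instance with closed domains and relations has a solution. (Kozik proves this for all algebras of bounded width.)

By (F1), the hard part of a request with temporary variables is equivalent to its projections to sets of at most $k$ ordinary variables. So for Theorem 2.1(a) it suffices to handle closed constraints of arity at most $k$, without temporary variables.

A round of *propagation* simultaneously deletes every value that lacks a supporting tuple, within the current domains, at some coordinate of some constraint. A value of $v$ survives $s$ rounds exactly when it extends to a solution of the depth-$s$ *unfolding* at $v$. This is the usual tree-shaped instance made of copies of variables and constraints. If the domains and relations absorb those of an arc consistent instance, they still do so after each round.

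The next lemma is essentially due to Kozik; see also [Bra22, §3.9].

**Lemma 2.2.** *Let $I$ be pq-consistent, with closed domains and relations. Let $I'$ be an arc consistent instance obtained by replacing each domain and relation with an absorbing subset. Then $I'$ has a solution.*

**Proof.** Shrink $I'$ until it is minimal with these properties, and call its domains $B_v$. By (F3), it suffices to show that $I'$ is pq-consistent. Take a closed walk at $v$ whose relation $P$ in $I$ is reflexive, and let $P'$ be its relation in $I'$. The set $S=\{a:(a,a)\in P'\}$ absorbs $A_v$. We show that $S=B_v$.

Let $U$ be the solution set of any unfolding of $I'$, and let $v_1,\dots,v_h$ be the copies of $v$ in it. Put
$$Z'=\{(u_0,\dots,u_h)\in U^{h+1}:(u_0(v_i),u_i(v_i))\in P'\text{ for }1\le i\le h\},$$
and define $Z$ in the same way using $P$. Then $Z'$ absorbs $Z$, and $Z$ contains the constant tuples. By arc consistency, $Z'$ projects onto $U$ in each coordinate. So (F2) gives a solution of the unfolding with every $v_i$ in $S$. Hence restricting $v$ to $S$ and propagating empties no domain, and minimality gives $S=B_v$. ∎

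## 3 Offline Rounding

This section proves the rounding theorem that the online algorithm needs. We work with a set $V$ of $N$ variables.

### 3.1 Relaxations and Defects

A *literal* is a pair $\lambda=(v,B)$ with $B\subseteq A$, read as the event $x_v\in B$. A *relaxation of distortion* $M\ge1$ consists of a distribution $p_v$ on $A$ for each $v$, a real function $\varphi$ on literals with $\varphi(v,A)=1$, and a pseudometric $\delta$ on literals. Writing
$$D(\lambda,\lambda')=\delta(\lambda,\lambda')+\varphi(\lambda)-\varphi(\lambda'),$$
we require for all $v,B,C$ that
$$D((v,B),(v,C))\le 2p_v(B\setminus C),\qquad \delta((v,B),(v,C))\ge p_v(B\triangle C)/M. \tag{1}$$
For example, a distribution $\mu$ on assignments gives a relaxation with $\varphi(\lambda)=\mu(\lambda)$ and $\delta(\lambda,\lambda')=\mu(\lambda\triangle\lambda')$. There $D(\lambda,\lambda')=2\mu(\lambda\setminus\lambda')$.

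In general $D$ may be negative, but it satisfies the triangle inequality. For $C\subseteq B$, applying (1) in both directions gives
$$p_v(B\setminus C)/M\le\varphi(v,B)-\varphi(v,C)\le2p_v(B\setminus C). \tag{2}$$
Let $|\lambda|=1-\varphi(\lambda)$. Then $|\lambda|\ge0$ and $|\lambda'|\le|\lambda|+D(\lambda,\lambda')$.

A *rule* of a constraint is an implication $\lambda_1\wedge\dots\wedge\lambda_m\Rightarrow\lambda_0$, with $m\ge1$, that holds for every tuple of its relation. Each literal is attached to a particular coordinate, and several may share a coordinate. Let $H=2M$. The constraint has *defect at most* $\gamma\ge0$ if all its rules, with premises in any order, satisfy
$$D(\lambda_1,\lambda_0)\le H^{m-1}\gamma+\sum_{i=2}^mH^{i-1}|\lambda_i|. \tag{3}$$
The defect plays the role of the probability of violating the constraint. The coefficients are chosen so that defects add along trees.

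**Lemma 3.1.**

(a) *Enlarging or projecting a relation does not increase its defect.*

(b) *Suppose a constraint has defect at most $\gamma$, and we restrict at most $k$ coordinates to sets of probability at least $1-q\gamma$. The result has defect at most $H^k(1+2kq)\gamma$.*

(c) *Suppose two constraints, of defects at most $\gamma_1$ and $\gamma_2$, are joined at one coordinate, where they have the same variable and the same projection. The join has defect at most $\gamma_1+\gamma_2$.*

**Proof.** The operations in (a) create no new rules. For (b), append the restrictions to a rule as its last premises. By (2), each has $|\lambda|\le2q\gamma$.

For (c), take a rule of the join. Say its conclusion lies in the second constraint, and count the shared coordinate as part of the second. If no premise lies in the first, we have a rule of the second, because the projections agree.

Otherwise let $i_1<\dots<i_h$ index the premises in the first constraint. Let $\lambda^*$ be the literal listing the values that they allow at the shared coordinate. These premises imply $\lambda^*$ in the first constraint. Replacing $\lambda_{i_1}$ by $\lambda^*$ and dropping $\lambda_{i_2},\dots,\lambda_{i_h}$ gives a rule of the second.

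If $i_1=1$, add the two instances of (3) and use the triangle inequality. If $i_1>1$, the first rule gives
$$|\lambda^*|\le H^{h-1}\gamma_1+\sum_{a=1}^hH^{a-1}|\lambda_{i_a}|.$$
Substitute this into (3) for the second rule, where $|\lambda^*|$ has coefficient $H^{i_1-1}$, and use $i_1+a-1\le i_a\le m$. ∎

### 3.2 The Rounding Algorithm

**Theorem 3.2.** *For any relaxation of distortion $M=(\log N)^{O(1)}$, there is a random assignment that violates each closed constraint of arity at most $k$ and defect at most $\gamma$ with probability at most $Q\gamma$, where*
$$Q=\exp\big(O(\sqrt{\log N\log\log N})\big).$$

Call a partial assignment *$\gamma$-safe* if it satisfies every closed constraint of arity at most $k$ and defect at most $\gamma$ whose variables are all assigned. We assign variables in rounds, lowering $\gamma$ each time.

**Lemma 3.3.** *There is $L=(M\log N)^{O(1)}$ such that the following holds for $0<L\gamma\le\theta\le1$. Let $x$ be a $\theta$-safe assignment to $F\subseteq V$. Let $W$ consist of the variables outside $F$ that have no value with probability in $(\gamma,\theta]$. Then $x$ has a random $\gamma$-safe extension that leaves each $v\in W$ unassigned with probability at most $L\gamma/\theta$.*

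**Proof.** Let $\gamma'=H^k(1+2kq)\gamma$. We take $L$ large enough that $\theta/\gamma'$ exceeds each polylogarithmic factor below. For $v\in W$ let $S_v=\{a:p_v(a)>\theta\}$, so that $p_v(S_v)\ge1-q\gamma>0$.

Consider all closed constraints on $F\cup W$ of arity at most $k$ and defect at most $\gamma$. Those inside $F$ already hold. For each remaining relation $R$, let $R^\circ$ be its restriction to the sets $S_v$ at the $W$-coordinates, and let $R^*\subseteq R$ be the closure of $R^\circ$ under $f$. Both have defect at most $\gamma'$ by Lemma 3.1.

Let $B$ be the projection of $R^\circ$ at a coordinate holding $v\in W$. The rule $(v,A)\Rightarrow(v,B)$ gives $p_v(A\setminus B)\le M\gamma'\le\theta$, so $B=S_v$. We define three instances on $W$ by projecting away the $F$-coordinates:

- $I^\circ$ uses the relations $R^\circ$ and the domains $S_v$.
- $I$ uses the relations $R^*$ and the closures of the $S_v$.
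- $I'$ is like $I$, but uses only the tuples of $R^*$ that agree with $x$.

The first two are arc consistent, and the relations of $I'$ absorb those of $I$. We now discard a few variables, with all constraints containing them, so that Lemma 2.2 applies.

*Making $I$ pq-consistent.* There are $O(\log^2N)$ functions $h_r$ on literals, each 1-Lipschitz for $\delta$, such that $\max_r|h_r(\lambda)-h_r(\lambda')|\ge\delta(\lambda,\lambda')/\Delta$ with $1\le\Delta=O(\log N)$ [Mat96]. Include also $h_0=0$. Let $w=\theta/(2\Delta M)$, pick $\xi\in[0,w)$ uniformly, and set
$$\psi_r=\varphi+h_r+\xi,\qquad b_r=\lfloor\psi_r/w\rfloor .$$
Discard $v$ if $\psi_r(\lambda)\bmod w<\gamma'$ for some $r$ and some literal $\lambda$ on $v$. This has probability $O(\log^2N)\cdot\gamma'/w$.

A step of $I^\circ$ that maps $\lambda$ to $\lambda'$ is a rule with one premise, so $\psi_r(\lambda)-\psi_r(\lambda')\le D(\lambda,\lambda')\le\gamma'$. Hence no $b_r$ decreases along a walk through the remaining variables. We also have two facts about sets $B,C\subseteq S_v$.

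(i) If $C\subsetneq B$, then $b_0(v,C)<b_0(v,B)$. This follows from (2).

(ii) If $b_r(v,B)=b_r(v,C)$ for all $r$, then $B=C$. Indeed, each $h_r$ then differs by less than $2w$ on the two literals. So their distance is less than $\theta/M$, and (1) applies.

Let $\alpha,\beta$ be closed walks at $v$. Choose $j\ge1$ so that the relation of $e=(\alpha\beta)^j$ equals its own square. For $a\in S_v$ put $C=\{a\}+e$. Then $(C\cup\{a\})+e=C$, so $a\in C$ by (i). The walk $e$ takes $C$ to $C+\alpha$ and then back to $C$, so $C+\alpha=C$ by (ii). Thus $e\alpha$ is reflexive on $S_v$. Its relation in $I$ is closed, so it is also reflexive on the closure of $S_v$.

*Making $I'$ arc consistent.* Let $s=\lfloor\theta/(k\gamma')\rfloor$, and let $B_v^i$ be the domain of $v$ after $i$ rounds of propagation in $I'$. We claim that $B_v^s\ne\emptyset$.

If not, the depth-$s$ unfolding at $v$ has no solution. Put the relations $R^*$ on this tree, restoring each $F$-coordinate as a separate free leaf. By arc consistency of $I$, the tree defines a nonempty closed relation on these leaves, and this relation misses the values given by $x$. By (F1), so does its projection $Z$ to some set of at most $k$ leaves.

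By arc consistency again, $Z$ is unchanged if we keep only the paths from the root to these leaves. They contain at most $ks$ constraints. So $Z$ has defect at most $ks\gamma'\le\theta$ by Lemma 3.1, contradicting the safety of $x$.

Now pick $i\in\{0,\dots,s-1\}$ uniformly, and discard $v$ if $B_v^i\ne B_v^{i+1}$. This has probability at most $q/s$. On the remaining variables, $I'$ restricted to the domains $B_v^i$ is arc consistent and absorbs $I$. Lemma 2.2 gives a solution, which is the required extension. ∎

**Proof of Theorem 3.2.** Assume $L\ge2$, and let $\Lambda=L\exp(\sqrt{\log N\log L})$. Start with the empty assignment. In round $j=1,\dots,K$ apply Lemma 3.3 with $\theta=\Lambda^{1-j}$ and $\gamma=\Lambda^{-j}$.

An unassigned variable lies outside $W$ in at most $q$ rounds, one for each of its values. So it is still unassigned after round $j$ with probability at most $(L/\Lambda)^{j-q}$. For a suitable $K=q+O(\sqrt{\log N/\log L})$, all variables are assigned with probability at least $1/2$. Condition on this event.

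Constraints of defect at most $\Lambda^{-K}$ always hold. If $\Lambda^{-j-1}<\gamma\le\Lambda^{-j}$ with $0\le j<K$, a constraint of defect at most $\gamma$ can fail only if one of its variables is unassigned after round $j$. This has probability at most $2k(L/\Lambda)^{j-q}\le2kL^K\Lambda^{q+1}\gamma$. The case $\gamma>1$ is trivial. ∎

## 4 Online MCS

We now prove Theorem 2.1(a). For a distribution $\mu$ on $A^n$, write $\delta_\mu(\lambda,\kappa)=\mu(\lambda\triangle\kappa)$.

### 4.1 A Potential for Information

**Lemma 4.1.** *There is a concave function $\Phi$ on distributions over $A^n$, and there are $L_0,M_0=O(\log n)$, with the following properties.*

(a) *If $y\sim\mu$ and $y'\sim\mu'$ are coupled in any way, then $|\Phi(\mu)-\Phi(\mu')|\le L_0\,\mathbf E\|y-y'\|$.*

(b) *Let $\mu'$ be a random distribution with mean $\mu$, and put $g=\mu'-\mu$. There are lengths $\ell(u)\in[0,4]$, depending on $\mu'$, with*
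$$\mathbf E\sum_u\ell(u)\le O(\log^2n)\big(\Phi(\mu)-\mathbf E\Phi(\mu')\big)+1/n,$$
*such that all literals $\lambda$ on $u$ and $\kappa$ on $v$ satisfy*
$$\max(\delta_\mu,\delta_{\mu'})\le M_0\big(\min(\delta_\mu,\delta_{\mu'})+\ell(u)+\ell(v)\big), \tag{4}$$
$$|g(\lambda)-g(\kappa)|\le\tfrac12\delta_{\mu'}+\ell(u)+\ell(v). \tag{5}$$
*The distances here are between $\lambda$ and $\kappa$.*

**Proof.** Let $X$ be the set of literals and $J=2\ln(1600|X|)$. Define
$$c_\mu(\lambda,\zeta)=\delta_\mu(\lambda,\zeta)+(\mu(\lambda)-\mu(\zeta))/J\ \ge\ \delta_\mu(\lambda,\zeta)/2 .$$
A *scale* is a power of two in $[n^{-2}/2,4]$. For each scale $\gamma$ let
$$\Phi_\gamma(\mu)=\min_P\sum_{\lambda,\zeta\in X}P(\lambda,\zeta)\big(c_\mu(\lambda,\zeta)+\gamma\ln P(\lambda,\zeta)\big).$$
The minimum is over $P\ge0$ such that, for every $\lambda$, the numbers $\pi_\lambda(\zeta)=P(\lambda,\zeta)+P(\zeta,\lambda)$ sum to one. Set $\Phi=\sum_\gamma\Phi_\gamma$.

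Each $\Phi_\gamma$ is a minimum of affine functions, and so is concave. For (a), let $e_\lambda$ be the probability that $y$ and $y'$ differ on the variable of $\lambda$. Then $c(\lambda,\zeta)$ changes by at most $2(e_\lambda+e_\zeta)$. So the objective at any feasible $P$ changes by at most $2\sum_\lambda e_\lambda=2^{q+1}\mathbf E\|y-y'\|$.

For (b), fix a scale, and let $P,P'$ be the minimizers for $\mu,\mu'$. They are positive, and Lagrange multipliers give
$$P(\lambda,\zeta)=a_\lambda a_\zeta e^{-c_\mu(\lambda,\zeta)/\gamma},$$
and likewise for $P'$. The diagonal entries show that $a_\lambda\le1$. Therefore
$$\pi_\lambda(\zeta)\le2e^{-\delta_\mu(\lambda,\zeta)/(2\gamma)},\qquad \ln\frac{P(\lambda,\zeta)}{P(\zeta,\lambda)}=\frac{2(\mu(\zeta)-\mu(\lambda))}{J\gamma}. \tag{6}$$

By the product form of $P'$, the objective for $\mu'$ at $P$ exceeds its minimum by $\gamma\sum P\ln(P/P')$. The expectation of that objective is $\Phi_\gamma(\mu)$. Since $P$ and $P'$ have equal total mass,
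$$\Phi_\gamma(\mu)-\mathbf E\Phi_\gamma(\mu')=\gamma\,\mathbf E\sum P\ln\frac{P}{P'}\ \ge\ \gamma\,\mathbf E\sum\big(\sqrt P-\sqrt{P'}\big)^2. \tag{7}$$
Let $\xi=1/(8J)$ and $\eta=\xi^2/(81\cdot400)$. Call $\lambda$ *good* at scale $\gamma$ if its row and column together contribute at most $\eta$ to the last sum.

*Claim. If $\lambda,\kappa$ are good and within distance $\gamma$ under $\delta_\mu$ or $\delta_{\mu'}$, then they are within $2J\gamma$ under both, and $|g(\lambda)-g(\kappa)|\le\gamma/4$.*

By symmetry assume $\delta_\mu(\lambda,\kappa)\le\gamma$. Call $\zeta$ *typical* for $\lambda$ if $\pi_\lambda(\zeta)\ge1/(400|X|)$ and $|\ln(P'/P)|\le\xi$ at both $(\lambda,\zeta)$ and $(\zeta,\lambda)$.

The first condition fails on $\pi_\lambda$-mass at most $1/400$. When it holds, (6) gives $\delta_\mu(\lambda,\zeta)\le J\gamma$. The two entries of $P$ are then within a factor $e^2$, so each is at least $\pi_\lambda(\zeta)/9$. If the second condition now fails, one of them contributes at least $\pi_\lambda(\zeta)\xi^2/81$ to the sum in (7). Hence the atypical literals have $\pi_\lambda$-mass at most $1/200$, and likewise for $\kappa$.

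Replacing $\lambda$ by $\kappa$ changes each cost by at most $2\gamma$. The normalization then puts $a_\lambda$ and $a_\kappa$ within a factor $e^2$, so $\pi_\lambda\le e^4\pi_\kappa$. As $(1+e^4)/200<1$, some $\zeta$ is typical for both.

For this $\zeta$ we have $\pi'_\lambda(\zeta)\ge1/(800|X|)$, so (6) for $\mu'$ gives $\delta_{\mu'}(\lambda,\zeta)\le J\gamma$. Subtracting the identities in (6) for $\mu$ and $\mu'$ gives $|g(\lambda)-g(\zeta)|\le\xi J\gamma=\gamma/8$. The same bounds hold for $\kappa$, which proves the claim.

Let $\ell(u)$ be the largest scale at which some literal on $u$ is not good, or the smallest scale if there is none. By (7),
$$\mathbf E\sum_u\ell(u)\le(2/\eta)\big(\Phi(\mu)-\mathbf E\Phi(\mu')\big)+1/n.$$
Given $\lambda,\kappa$, put $t=\min(\delta_\mu,\delta_{\mu'})+2\ell(u)+2\ell(v)$, and apply the claim at the power of two in $[t,2t)$. This gives (4) and (5) with $M_0=8J$. If that power exceeds $4$, then $t>4$ and both are trivial. ∎

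### 4.2 Choosing a Starting Point

**Lemma 4.2.** *There is $Q=\exp(O(\sqrt{\log n\log\log n}))$ with the following property. Let $(\sigma,y)$ be a finitely supported random pair, where $\sigma$ is a request sequence and $y=(y_0,y_1,\dots)$ serves it from $y_0$ with $\mathrm{cost}(y)\le4n$. Let $\mu$ be the law of $y_0$, and $\mu_\sigma$ its law given $\sigma$. Then there is a random $x\in A^n$, independent of $(\sigma,y)$, such that*
$$\mathbf E\,\mathrm{OPT}(\sigma;x)\le Q\big(\mathbf E\,\mathrm{cost}(y)+\Phi(\mu)-\mathbf E\Phi(\mu_\sigma)+1/n\big),$$
*and $\mathbf E\|x-z\|\le Q\,\mathbf E\|y_0-z\|$ for every fixed $z\in A^n$.*

**Proof.** Let $\ell_\sigma$ and $g_\sigma$ be given by Lemma 4.1 for $\mu'=\mu_\sigma$, and put
$$b_\sigma=\mathbf E[\mathrm{cost}(y)\mid\sigma]+\sum_u\ell_\sigma(u).$$
Both $b_\sigma$ and $\mathrm{OPT}(\sigma;x)$ are always $O(n)$. By Hoeffding's inequality and a union bound, there is a list of $O(n^5)$ sequences on which the averages of $b_\sigma$, and of $\mathrm{OPT}(\sigma;x)$ for every $x\in A^n$, are within $1/n$ of their expectations. Call the entries of this list *scenarios*.

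*The variables.* Fix a scenario $\sigma$. By Carathéodory's theorem, we can replace the conditional law of $y$ by a law $\nu_\sigma$ on $O(n^2)$ of its trajectories, keeping the expected cost and the pairwise marginals of $y_0$. Each trajectory makes at most $4n$ changes.

Cut the timeline of each $u\in[n]$ into maximal intervals on which none of these trajectories changes $u$, and create one variable per interval. Then $\nu_\sigma$ is a joint distribution on these variables. We also create $n$ *hub* variables, shared by all scenarios, with joint distribution $\mu$. In total there are $N=n^{O(1)}$ variables. Each hub literal $\lambda=(u,B)$ has a *twin* $\lambda_\sigma$ on the first interval of $u$ in each scenario.

*The metric.* Write $\delta_\sigma(\zeta,\zeta')=\nu_\sigma(\zeta\triangle\zeta')$. Form a graph on the literals, with edge lengths $\delta_\mu$ inside the hub, $\delta_\sigma$ inside scenario $\sigma$, and $\ell_\sigma(u)$ between a literal on $u$ and its twin. Let $\delta$ be half the shortest-path distance.

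By (4), an excursion from the hub through a scenario has length at least $1/M_0$ times the $\delta_\mu$-distance between its ends. So the same holds for every path between hub literals. By (4) again, a path that leaves scenario $\sigma$ and returns has length at least $1/M_0^2$ times the $\delta_\sigma$-distance between its ends. Taking the $p_v$ to be the marginals of $\mu$ and $\nu_\sigma$, we get the second part of (1) with $M=2M_0^2$.

*The function $\varphi$.* On the hub let $\varphi(\lambda)=\mu(\lambda)$. On scenario $\sigma$ define
$$G(\zeta)=\min_{\lambda=(u,B)\text{ in the hub}}\Big(g_\sigma(\lambda)+\ell_\sigma(u)+\tfrac12\delta_\sigma(\lambda_\sigma,\zeta)\Big).$$
This function is $\frac12$-Lipschitz for $\delta_\sigma$, and (5) gives $|G(\lambda_\sigma)-g_\sigma(\lambda)|\le\ell_\sigma(u)$. It takes a single value $G_0$ on the literals $(v,A)$, and $|G_0|\le\ell_\sigma(u)$ for all $u$. Set $\varphi(\zeta)=\nu_\sigma(\zeta)-G(\zeta)+G_0$.

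Then $\varphi(v,A)=1$, and $D\le3\ell_\sigma(u)$ in both directions between twins. Inside a scenario,
$$D(\zeta,\zeta')\le\delta_\sigma(\zeta,\zeta')+\nu_\sigma(\zeta)-\nu_\sigma(\zeta')=2\nu_\sigma(\zeta\setminus\zeta').$$
The same bound holds in the hub with $\mu$. This gives the first part of (1), so we have a relaxation.

*The defects.* Suppose a constraint inside the hub or inside one scenario fails with probability $\varepsilon$ under the distribution there. For any of its rules, a union bound and (2) give $D(\lambda_1,\lambda_0)\le2\varepsilon+H\sum_{i\ge2}|\lambda_i|$. So its defect is at most $2\varepsilon$.

Next consider equality between a hub variable $u$ and its first interval in $\sigma$, and put $\eta=3\ell_\sigma(u)$. A rule has $B_1\cap\dots\cap B_m\subseteq B_0$. Moving its literals to the hub gives
$$D(\lambda_1,\lambda_0)\le2\eta+2\sum_{i\ge2}p_u(A\setminus B_i)\le2\eta+H\sum_{i\ge2}(|\lambda_i|+\eta).$$
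Since $(m-1)H\le H^{m-1}$, the defect is at most $3\eta=9\ell_\sigma(u)$.

*Rounding.* Apply Theorem 3.2, with factor $Q_0$, and let $x$ be the assignment to the hub. Each scenario receives a trajectory. The cost of following it from $x$ is at most the total penalty of the violated request constraints, plus the number of violated equalities between consecutive intervals and between the hub and first intervals. Hard constraints have defect zero and always hold. Hence $\mathbf E_x\mathrm{OPT}(\sigma;x)\le9Q_0b_\sigma$ for each scenario.

Averaging over the list and using Lemma 4.1(b) gives the first bound, with $Q=O(Q_0\log^2n)$. The second follows because the hub constraint $x_u=z_u$ has defect at most $2\Pr[y_0(u)\ne z_u]$. ∎

### 4.3 The Recursion

Let $C(m)$ be the least number such that, from every start $x_0$, some randomized online algorithm has expected cost at most $C(m)$ on every $\sigma$ with $\mathrm{OPT}(\sigma;x_0)\le m$. For $m<1$ it is optimal never to move, so $C(m)\le m$.

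**Lemma 4.3.** *For $1\le m\le4n$ and $1\le\Lambda\le n$,*
$$C(m)\le O(\Lambda\log n)\cdot\big(Qm+C(4Qm/\Lambda)\big).$$

**Proof.** A randomized algorithm specifies a distribution on feasible assignments for each history. These specifications form a compact product space, on which the expected cost of a fixed sequence is continuous. So it suffices to handle each finite family of sequences. By the minimax theorem, we may then assume that $\sigma$ has a known, finitely supported distribution. Pad the sequences with empty requests to a common length $T$.

Fix an optimal trajectory $y$ for each $\sigma$, and let $k_t$ be its cost at step $t$. Let $\mathcal F_t$ denote the first $t$ requests, and let $\mu_t$ be the law of $y_t$ given $\mathcal F_t$. Define
$$a_t=\mathbf E\big[(L_0+1)k_t+\Phi(\mu_{t-1})-\Phi(\mu_t)\mid\mathcal F_{t-1}\big].$$
For a stopping time $\tau\ge s$, let $\mu'$ be the law of $y_s$ given $\mathcal F_\tau$. Telescoping and applying Lemma 4.1(a) to $\mu'$ and $\mu_\tau$ gives
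$$\mathbf E\Big[\sum_{s<t\le\tau}a_t\,\Big|\,\mathcal F_s\Big]\ \ge\ \mathbf E\Big[\sum_{s<t\le\tau}k_t+\Phi(\mu_s)-\Phi(\mu')\,\Big|\,\mathcal F_s\Big]. \tag{8}$$
The right side is nonnegative by concavity, so $a_t\ge0$. Since $\|y_T-x_0\|\le m$, we also have $\mathbf E\sum_ta_t\le(2L_0+1)m$.

Put $\beta=m/\Lambda\ge1/n$ and $m'=4Q\beta$. The algorithm works in phases. A phase beginning after step $s$ proceeds as follows.

1. Let $\tau\le T$ be the last time with $a_{s+1}+\dots+a_\tau\le\beta$. This is a stopping time, because $a_t$ is known before step $t$.
2. Conditioned on $\mathcal F_s$, apply Lemma 4.2 to the requests in $(s,\tau]$ and the trajectory $y_s,\dots,y_\tau$, and draw $x$.
3. Follow the algorithm for $C(m')$ started at $x$. Continue while $t\le\tau$ and the requests in $(s,t]$ have optimum at most $m'$ from $x$.
4. At the first step $t$ where either condition fails, move to a point $z$ with $\|z-x_0\|+c_t(z)\le m$, and end the phase. Such a point exists, since $y_t$ is one.

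A phase starts within distance $m$ of $x_0$, and $\mathbf E\|x-x_0\|\le Qm$. If the recursive algorithm pays $r$, the phase costs at most $2m+2\|x-x_0\|+2r$. So its expected cost, given the past, is $O(Qm+C(m'))$.

Call the phase *complete* if the requests in $(s,\tau]$ have optimum at most $m'$ from $x$. By (8) and Lemma 4.2, that optimum has expectation at most $2Q\beta$. So each phase is complete with conditional probability at least $1/2$.

A complete phase either ends the input or includes step $\tau+1$, in which case its $a_t$ sum to more than $\beta$. The expected number of phases is therefore at most $2(1+(2L_0+1)\Lambda)$. ∎

**Proof of Theorem 2.1(a).** Take $Q=\exp(\Theta(\sqrt{\log n\log\log n}))$, $Z=\exp(\sqrt{\log n\log Q})$ and $\Lambda=4QZ\le n$. Lemma 4.3 gives
$$\frac{C(m)}m\le O(Q^2Z\log n)+O(Q\log n)\cdot\frac{C(m/Z)}{m/Z}.$$
The recursion has depth $O(\log n/\log Z)$. Hence $C(m)\le\rho m$ for all $m\le4n$, where $\log\rho=O(\sqrt{\log n\log Q})$. This is the ratio claimed in the theorem.

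It remains to remove the knowledge of $m$. Stay at $x_0$ while the optimum of the current prefix is below $1$. After that, follow the algorithm for the least power of two $m$ that is at least this optimum, simulating it from the beginning. Switching between these algorithms through $x_0$ at most doubles their total cost. So we pay $O(\rho)$ times the optimum, as long as the optimum is at most $2n$.

When it first exceeds $2n$, serve that request at a minimizer of $c_t$, and start a new *epoch* from there. Any offline solution pays more than $n$ during a finished epoch, since changing the start saves at most $n$. We pay $O(\rho n)$, plus at most that solution's penalty on the last request. An unfinished final epoch is charged to the previous one, if there is one. ∎

## 5 Hardness without Near-Unanimity

We now prove Theorem 2.1(b). A relation is *definable* if it can be built from $\Gamma$ by conjunction and existential quantification, that is, imposed using temporary variables. These are exactly the relations preserved by all polymorphisms of $\Gamma$ [Gei68].

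**Lemma 5.1.** *If $\Gamma$ has no NU polymorphism, then it defines one of the following.*

(i) *Equations: the relation $\pi(a)+\pi(b)=\pi(c)+\pi(d)$, where $\pi$ maps a subset of $A$ onto a nonzero vector space $G$ over a prime field.*

(ii) *A switch: for some $r$ and some $\mathbf 0,\mathbf 1\in A^r$, a relation $R\subseteq(A^r)^3$ containing*
$$(\mathbf 0,\mathbf 0,\mathbf 0),\ (\mathbf 0,\mathbf 1,\mathbf 1),\ (\mathbf 1,\mathbf 0,\mathbf 0),\ (\mathbf 1,\mathbf 1,\mathbf 1),\ (\mathbf 1,\mathbf 0,\mathbf 1),$$
*such that $\mathbf 1$ is not reachable from $\mathbf 0$ in the digraph $\{(s,t):(\mathbf 0,s,t)\in R\}$.*

**Proof.** The polymorphisms form an idempotent algebra on $A$. Let $\mathcal V$ be the variety it generates. A finite language with a congruence distributive variety has an NU polymorphism [Bar13], and a modular meet-semidistributive lattice is distributive. So $\mathcal V$ fails to be congruence meet-semidistributive or fails to be congruence modular.

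In the first case, some quotient of a subalgebra is a nontrivial simple affine algebra, or a two-element algebra of projections [HM88, Val09]. This gives (i).

In the second case, let $\mathbf 0,\mathbf 1\in A^{A^2}$ be the tables of the two binary projections. They generate the free algebra of $\mathcal V$ on two generators. Let $R$ be generated by the five listed triples. A path from $\mathbf 0$ to $\mathbf 1$ would give terms $t_1,\dots,t_h$ satisfying
$$t_i(x,x,y,y,y)=x,\qquad t_i(x,y,x,y,y)=t_{i+1}(x,y,x,y,x),$$
$$t_1(x,y,x,y,x)=x,\qquad t_h(x,y,x,y,y)=y.$$

By [Gum83], a variety is congruence modular if it has the following *shifting property*. Whenever congruences satisfy $\alpha\wedge\beta\le\gamma$, and $a\,\alpha\,b$, $c\,\alpha\,d$, $a\,\beta\,c$, $b\,\beta\,d$ and $c\,\gamma\,d$, we have $a\,\gamma\,b$.

The terms would give this property. Put $u_i=t_i(a,b,c,d,c)$ and $v_i=t_i(a,b,c,d,d)$, so that $u_i\,\gamma\,v_i$. All these elements are $\alpha$-related to $a$. The pairs $(a,u_1)$, $(v_i,u_{i+1})$ and $(v_h,b)$ are also $\beta$-related, and hence $\gamma$-related. Thus $a\,\gamma\,b$. So there is no such path, and (ii) holds. ∎

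Our instances only add hard constraints, and one assignment satisfies them all. We can repeat an instance after pinning all variables to their initial values, so an additive constant in the competitive guarantee does not help.

We will also use the following reduction. Suppose such an instance has switching costs $w_u$ and a total of $W$ ordinary and temporary variables. Replace each ordinary $u$ by $1+\lfloor Ww_u\rfloor$ copies tied by equalities, and make the temporary variables ordinary. Online costs grow by a factor of at least $W$, while a fixed assignment of cost $\omega\ge1$ now costs at most $2W\omega$. This removes both weights and temporary variables.

#### Equations

Take a linear code over $G$ of length $h$, with dimension and distance $\Omega(h)$. It has a definition of size $O(h^2)$. Impose the code, and then reveal the information symbols of a random codeword one at a time.

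Each symbol contradicts the algorithm's current codeword with probability at least $1/2$, forcing $\Omega(h)$ changes. The algorithm pays $\Omega(h^2)$ and the optimum pays at most $h$. So the ratio is $\Omega(n)$ with temporary variables, and $n^{\Omega(1)}$ without them.

#### Switches

In the *formula game*, monotone formulas over a weighted ground set $E$ arrive online. The player maintains a growing set $X\subseteq E$ that satisfies them all, and pays its final weight.

A switch simulates this game. Give each $e\in E$ a block $b_e$ of $r$ variables, initially $\mathbf 0$, each with the weight of $e$. Associate a binary relation with each formula: $R(b_e,\cdot,\cdot)$ for the element $e$, intersection for AND, and composition for OR. (An empty OR gives equality.) To request a formula, require that its relation contain $(\mathbf 0,\mathbf 1)$. This definition has size linear in the formula.

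Two facts follow by induction on the formula. If it is false on $\{e:b_e\ne\mathbf 0\}$, its relation lies within the reachability relation of the digraph in Lemma 5.1(ii). If all blocks are $\mathbf 0$ or $\mathbf 1$, its relation contains $(\mathbf 0,\mathbf 0)$ and $(\mathbf 1,\mathbf 1)$, and also contains $(\mathbf 0,\mathbf 1)$ when the formula is true. So the blocks that an algorithm has ever changed form a valid set $X$, and lower bounds for the game transfer up to the constant factor $r$.

**Lemma 5.2.** *With unit weights, the formula game has randomized competitive ratio $\Omega(\sqrt{|E|})$.*

**Proof.** Let $E=[d]\times[64d]$. For each $z\in\{0,1\}^d$, choose a set $Y_z$ with one uniformly random element from each row. For $j\le d$, the probability that $j$ given sets cover fewer than $jd/2$ elements is at most $2^{jd}64^{-jd/2}=4^{-jd}$. By a union bound, we can fix the sets so that this never happens.

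Pick $z$ uniformly. For $i=0,\dots,d$, request that $X$ contain some $Y_{z'}$ where $z'$ agrees with $z$ in the first $i$ bits. After each request with $i<d$, mark one such $z'$. The next bit rules it out with probability $1/2$, and the marks that are ruled out are distinct. Hence $\mathbf E|X|\ge d^2/4$, while $|Y_z|=d$. ∎

This proves the bound with temporary variables. These formulas are exponentially large, so the bound without temporary variables needs the next lemma, which we prove in Appendix A.

**Lemma 5.3.** *Fix $0<\varepsilon<1$. For all large $T$ there is a random sequence of $T$ formulas, with total size and ground set size $\exp(O((\log T)^{1+\varepsilon}))$, such that some set of weight $1$ satisfies them all, while every online player pays $T^{\Omega(1)}$ in expectation.*

After removing weights and temporary variables, we have $\log n=O((\log T)^{1+\varepsilon})$. The ratio is therefore $\exp(\Omega((\log n)^{1/(1+\varepsilon)}))$. Since $1/(1+\varepsilon)>1-\varepsilon$, this completes the proof of Theorem 2.1(b). ∎

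## 6 Conclusions

We have shown that near-unanimity divides online multistage constraint problems into two classes with provably different competitive ratios. With temporary variables, it is exactly the condition for a subpolynomial ratio.

Our bounds leave room on both sides. Is the ratio polylogarithmic for every NU language? Is it polynomial for every other language, even without temporary variables? Our algorithm comes from the minimax theorem, and we would like one that runs in polynomial time. It would also be useful to allow switching costs with unbounded spread, and to find a criterion that covers global constraints such as matroid bases.

## References

[AGGT20] C. J. Argue, A. Gupta, G. Guruganesh, Z. Tang. Chasing convex bodies with linear competitive ratio. SODA 2020.

[AS03] S. Arora, M. Sudan. Improved low-degree testing and its applications. *Combinatorica*, 2003.

[Bar13] L. Barto. Finitely related algebras in congruence distributive varieties have near unanimity terms. *Canad. J. Math.*, 2013.

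[BBLS23] S. Bhattacharya, N. Buchbinder, R. Levin, T. Saranurak. Chasing positive bodies. FOCS 2023.

[BCLL19] S. Bubeck, M. Cohen, J. Lee, Y. T. Lee. Metrical task systems on trees via mirror descent and unfair gluing. SODA 2019.

[BCN14] N. Buchbinder, S. Chen, J. Naor. Competitive analysis via regularization. SODA 2014.

[BCV13] S. Bova, H. Chen, M. Valeriote. Generic expression hardness results for primitive positive formula comparison. *Inf. Comput.*, 2013.

[BEK19] E. Bampis, B. Escoffier, A. Kononov. LP-based algorithms for multistage minimization problems. arXiv:1909.10354.

[BK16] L. Barto, M. Kozik. Robustly solvable constraint satisfaction problems. *SIAM J. Comput.*, 2016.

[BKW12] L. Barto, M. Kozik, R. Willard. Near unanimity constraints have bounded pathwidth duality. LICS 2012.

[BLS92] A. Borodin, N. Linial, M. Saks. An optimal on-line algorithm for metrical task system. *J. ACM*, 1992.

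[BP75] K. Baker, A. Pixley. Polynomial interpolation and the Chinese remainder theorem for algebraic systems. *Math. Z.*, 1975.

[Bra22] Z. Brady. Notes on CSPs and polymorphisms. arXiv:2210.07383.

[DFK+11] I. Dinur, E. Fischer, G. Kindler, R. Raz, S. Safra. PCP characterizations of NP: toward a polynomially-small error-probability. *Comput. Complexity*, 2011.

[DHL25] I. DeHaan, N. Huang, E. Lee. On the constant-factor approximability of minimum cost constraint satisfaction problems. arXiv:2507.08693.

[DKK+19] V. Dalmau, M. Kozik, A. Krokhin, K. Makarychev, Y. Makarychev, J. Opršal. Robust algorithms with polynomial loss for near-unanimity CSPs. *SIAM J. Comput.*, 2019.

[DKM18] V. Dalmau, A. Krokhin, R. Manokaran. Towards a characterization of constant-factor approximable finite-valued CSPs. *J. Comput. Syst. Sci.*, 2018.

[DN26] I. Doron-Arad, J. Naor. A tight $\widetilde\Omega(\sqrt m)$ information-theoretic lower bound for randomized online set cover. arXiv:2609.12183.

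[Gei68] D. Geiger. Closed systems of functions and predicates. *Pacific J. Math.*, 1968.

[GTW14] A. Gupta, K. Talwar, U. Wieder. Changing bases: multistage optimization for matroids and matchings. arXiv:1404.3768.

[Gum83] H. P. Gumm. Geometrical methods in congruence modular algebras. *Mem. AMS*, 1983.

[HM88] D. Hobby, R. McKenzie. *The Structure of Finite Algebras*. AMS, 1988.

[KKOV07] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.

[Koz21] M. Kozik. Solving CSPs using weak local consistency. *SIAM J. Comput.*, 2021. See also arXiv:1605.00565, Theorem A.2.

[Mat96] J. Matoušek. On the distortion required for embedding finite metric spaces into normed spaces. *Israel J. Math.*, 1996.

[RW24] R. Rajaraman, O. Wasim. Competitive capacitated online recoloring. arXiv:2408.05370.

[Sel20] M. Sellke. Chasing convex bodies optimally. SODA 2020.

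[Val09] M. Valeriote. A subalgebra intersection property for congruence distributive varieties. *Canad. J. Math.*, 2009.

## A Lower Bounds: Small Formulas

We prove Lemma 5.3. The adversary reveals the values of a random polynomial one at a time, and the formulas force the player to buy a noticeable part of a new encoding for many of them. Notation here is local to the appendix. We use the low-degree test of Arora and Sudan.

**Theorem A.1** [AS03]. *There is an absolute constant $C$ with the following property. Let $|\mathbb F|\ge(2md/\eta)^C$ and $g:\mathbb F^m\to\mathbb F$. Suppose that on a random line, the best univariate polynomial of degree at most $d$ agrees with $g$ on an expected fraction at least $\eta$ of the points. Then some polynomial of total degree at most $d$ agrees with $g$ on at least an $(\eta/2)^C$ fraction of $\mathbb F^m$.*

Let $\mathbb F$ be a prime field of size $\Theta(T^{C'})$, where $C'$ is a sufficiently large constant depending on $\varepsilon$.

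### A.1 The Encoding

An *$(s,d)$-system* has a set of *cells*, each with a set of labels. Its ground set consists of the (cell, label) pairs. It encodes each $s$-variate polynomial $P$ of degree at most $d$ by one label per cell.

A *claim* states that $P(z_i)=a_i$ for $i=1,\dots,s$. Each claim has a monotone formula, satisfied by the encoding of every polynomial that meets the claim. It also has a distribution on cells, depending only on the points $z_i$. The *load* of the claim in a set $X$ is the expected number of labels that $X$ holds at a cell drawn from this distribution.

The trivial system has one cell, labeled by $P$ itself. The formula for a claim is the OR of the labels that meet it.

We can also build a system recursively, using a parameter $b$. Put $h=\lfloor d^{1/b}\rfloor+1$, $m=sb$ and $d'=mh$. Let $\iota(z)=(z_j^{h^i})_{j\le s,\,0\le i<b}\in\mathbb F^m$. Writing exponents in base $h$ gives $P=\widehat P\circ\iota$ with $\deg\widehat P\le d'$. The system consists of:

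- a *point cell* for each $x\in\mathbb F^m$, labeled by $\widehat P(x)$;
- for each affine map $\alpha:\mathbb F^{s+1}\to\mathbb F^m$, a copy of an $(s+1,d')$-system encoding $\widehat P\circ\alpha$.

Fix an affine basis $e_1,\dots,e_{s+2}$ of $\mathbb F^{s+1}$. The formula for a claim is
$$\bigwedge_{\alpha,\,t}\ \bigvee_{a\in\mathbb F}\ \Big[(\alpha(t),a)\ \wedge\ \Psi_\alpha(e_1,\dots,e_s,t;\,a_1,\dots,a_s,a)\Big].$$
Here $\alpha$ ranges over the maps with $\alpha(e_i)=\iota(z_i)$ for $i\le s$, the point $t$ ranges over $\mathbb F^{s+1}$, and $\Psi_\alpha$ is the formula for the indicated subclaim in copy $\alpha$. With probability $1/2$, the claim's distribution picks a uniform point cell. Otherwise it picks a uniform such pair $(\alpha,t)$ and uses the distribution of the subclaim.

Start with $(s,d)=(1,T)$, and recurse $\lceil1/\varepsilon\rceil$ times with $b=\lceil(\log T)^\varepsilon\rceil$. Since $\log d'\le(\log d)/b+\log(2sb)$, the degree falls to $(\log T)^{O(1)}$. One more step, with a large constant $b$, reaches parameters with $(d+1)^s=O((\log T)^\varepsilon)$. There we use the trivial system. The depth is constant, so all sizes are $|\mathbb F|^{O((\log T)^\varepsilon)}$, as required.

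### A.2 Decoding Small Sets

**Lemma A.2.** *Each $(s,d)$-system in this construction has a constant $c$ and a degree bound $\tilde d=T^{O(1)}$, both independent of $C'$, with the following property. For every set $X$ and integer $2\le K\le8^sT$, there is a list of at most $K^c$ polynomials of degree at most $\tilde d$, such that every claim of load at most $K$ whose formula $X$ satisfies is met by a listed polynomial.*

**Proof.** This is clear for the trivial system. For a recursive system, let $c'$ and $\tilde d'$ be the parameters of its copies. Put $K'=(8K)^{c'}$ and $\eta=\frac12(128KK')^{-C}$.

Let $X(x)$ be the set of labels at point $x$. We may assume its average size is at most $2K$, since otherwise no claim has load at most $K$. Call a polynomial $U$ on $\mathbb F^m$ of degree at most $\tilde d'$ *heavy* if $U(x)\in X(x)$ for at least an $\eta$ fraction of the points.

Distinct polynomials agree on at most a $\tilde d'/|\mathbb F|$ fraction of the points. So $j$ heavy polynomials account for at least $j\eta-j^2\tilde d'/|\mathbb F|$ labels per point on average. As $\mathbb F$ is large, there are at most $4K/\eta$ of them. Our list consists of the polynomials $U\circ\iota$ with $U$ heavy. They have degree at most $\tilde d'h^b\le\tilde d'2^bd=T^{O(1)}$.

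Suppose $X$ satisfies the formula of a claim of load at most $K$ that no listed polynomial meets. Let $X'(x)$ be $X(x)$ with the values of all heavy polynomials removed. For a random pair $(\alpha,t)$, the subclaim has load at most $8K$ with probability at least $3/4$. In that case the list of copy $\alpha$, which has size at most $K'$, contains a polynomial $G$ with $G(e_i)=a_i$ for $i\le s$ and $G(t)\in X(\alpha(t))$.

Any listed $G$ with these values at the $e_i$ differs from $U\circ\alpha$ for every heavy $U$. By a union bound, the probability that some such pair agrees at $t$ is $o(1)$. Also, $\alpha(t)$ is nearly uniform, so $|X(\alpha(t))|>16K$ with probability at most $1/8+o(1)$. Thus, with probability at least $1/2$, the set $X'(\alpha(t))$ has size at most $16K$ and contains $G(t)$ for some $G$ in the list of $\alpha$.

Let $G_\alpha$ be the $i$-th polynomial in that list. Let $g(x)$ be the $j$-th element of $X'(x)$, or $x_1^{\tilde d'+1}$ if there is none. For some fixed $i\le K'$ and $j\le16K$,
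$$\Pr[G_\alpha(t)=g(\alpha(t))]\ge1/(32KK').$$

The images of $e_{s+1}$ and $e_{s+2}$ under $\alpha$ are independent and uniform. Hence $\alpha$ maps a random line to a random line of $\mathbb F^m$, up to statistical distance $O(1/|\mathbb F|)$. So $g$ has average agreement at least $1/(64KK')$ on lines. By Theorem A.1, some $U$ of degree at most $\tilde d'$ agrees with $g$ on a $2\eta$ fraction of the points.

This $U$ agrees with $x_1^{\tilde d'+1}$ on at most an $\eta$ fraction. So $U(x)\in X'(x)$ on at least an $\eta$ fraction, and $U$ is heavy. This contradicts the definition of $X'$. ∎

**Proof of Lemma 5.3.** Pick a uniformly random univariate $P$ of degree at most $T$. At step $i$, request the formula for the claim that the value at $i$ is $P(i)$. Weight each element by the probability of its cell, averaged over the distributions of the $T$ claims. These weights do not depend on $P$. The encoding of $P$ has weight $1$, and the weight of any set is its average load.

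Fix a deterministic player, and let $X_i$ be its set after step $i$. Take $K=\lfloor(T/4)^{1/c}\rfloor$, where $c$ is chosen so that $4K/\eta\le K^c$ in the proof above. Let $\mathcal H_i$ be the set of top-level heavy polynomials for $X_i$. These sets only grow with $i$.

The values $P(i)$ are independent and uniform. So with probability at least $1-T^2/|\mathbb F|\ge1/2$, there is no step $i$ at which $|\mathcal H_{i-1}|\le T/4$ and some $U\in\mathcal H_{i-1}$ has $U(\iota(i))=P(i)$.

Suppose this event holds and $X_T$ has weight at most $K/2$. Then at least $T/2$ claims have load at most $K$ in $X_T$. In particular $|\mathcal H_T|\le K^c\le T/4$. For each such claim $i$, the proof of Lemma A.2 gives $U\in\mathcal H_i$ with $U(\iota(i))=P(i)$, and this $U$ is not in $\mathcal H_{i-1}$. Hence $|\mathcal H_T|\ge T/2$, a contradiction. The expected weight of $X_T$ is therefore at least $K/4=T^{\Omega(1)}$. ∎
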